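\documentclass{elsarticle}
\usepackage[a4paper, margin=3.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\En}{\mathcal E}
\newcommand{\tc}{t_{\mathrm{cov}}}
\newcommand{\tk}{t^{(k)}_{\mathrm{cov}}}
\newcommand{\tkb}{\overline t{}^{(k)}_{\mathrm{cov}}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\begin{frontmatter}
\title{Fast-forwarding and the speed-up of parallel random walks on finite graphs}
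\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the factor by which $k$ independent random walks, started together at a worst-case vertex, cover a finite connected graph faster than one walk. This speed-up is at most a universal constant times $k$. For $k$ up to the number of vertices, it is at least a universal constant times $\log k$. This proves two conjectures of Alon, Avin, Kouck\'y, Kozma, Lotker and Tuttle. Both orders are attained, and both bounds hold for every finite reversible Markov chain. We also show that the starting points with speed-up at least $\theta k$ have stationary mass $O(1/\theta)$, which is optimal.

For the upper bound we fast-forward the walks, i.e.\ we erase the steps they take outside a domain. This lets us compare walks from one vertex with a Gaussian free field whose mass is concentrated around that vertex.

For the lower bound we assemble one long walk from pieces of the parallel ones, using a Gaussian lower bound on the probability of hitting a vertex early.
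\end{abstract}

\begin{keyword}
cover time \sep multiple random walks \sep fast-forwarding \sep Gaussian free field
\MSC[2020]{60J10; 05C81; 60G15; 60J45}
\end{keyword}
\end{frontmatter}

\tableofcontents

\section{Introduction}

Sending out several independent random walks is one of the simplest ways to explore a network in parallel. The method underlies time--space trade-offs for graph connectivity \cite{BKRU}, and the time that the walks need to visit every vertex has been studied on many families of graphs \cite{AAKKLT,CFR,ER,ES,HS,RSS}. For a single walk, the theorem of Ding, Lee and Peres \cite{DLP} gives this cover time up to a universal constant on every graph. Much less is known about what is gained by adding walks. Let $\tk(v)$ be the expected number of steps until $k$ independent walks, all started at $v$, have together visited every vertex, and put
\[
\tk=\max_v\tk(v),\qquad \tc=t^{(1)}_{\mathrm{cov}},\qquad S^{(k)}=\tc/\tk .
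\]
Alon, Avin, Kouck\'y, Kozma, Lotker and Tuttle \cite{AAKKLT} found that the \emph{speed-up} $S^{(k)}$ has order $k$ on complete graphs and order $\log k$ on cycles. In 2008 they conjectured that these are the extreme cases. That is, there should be universal constants $c,C>0$ such that every connected graph on $n$ vertices satisfies
\begin{equation}\label{eq:conj}
S^{(k)}\le Ck\quad (k\ge1)\qquad\text{and}\qquad S^{(k)}\ge c\log k\quad(k\le n).
\end{equation}
Both statements are sensitive to their hypotheses. The first fails for a prescribed start, such as the centre of a barbell \cite{AAKKLT}, and it fails for independent stationary starts on the cycle \cite{RSS}. The second fails on the directed cycle, where there is no speed-up at all.

The best general upper bound that we know of is $S^{(k)}=O(k\log n)$, due to Efremenko and Reingold \cite{ER} and to Els\"asser and Sauerwald \cite{ES}. The latter work also verifies the linear bound on a large class of graphs. Rivera, Sauerwald and Sylvester \cite{RSS} determined $\tk$ on several fundamental families. The closest work to ours is that of Hermon and Sousi \cite{HS}. For independent stationary starts they prove that the cover time is $O(\tc/k)$, and that this order is exact when $k\le\tc/t_{\mathrm{rel}}$. For the worst $k$-tuple of starts they obtain the order $\tc/k$ when $k\le \tc/t_{\mathrm{mix}}$. Here $t_{\mathrm{rel}}$ and $t_{\mathrm{mix}}$ are the relaxation time and the mixing time of the lazy walk. For deterministic rotor walks, the analogue of \eqref{eq:conj} is proved in \cite{DKPU}. To our knowledge, both conjectures have remained open for random walks.

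In this article we prove both, for all finite reversible chains. Let $\pi$ be the stationary distribution and $\thit$ the largest expected hitting time. Let $\tkb\ge\tk$ be the expected cover time from the worst $k$-tuple of starting points. The following statement collects Theorems \ref{thm:upper} and \ref{thm:lower}, and Table \ref{tab} sets it against earlier work.

\begin{theorem}\label{thm:intro}
There is a universal constant $C$ such that every irreducible reversible Markov chain on $n\ge2$ states has the following properties.
\begin{enumerate}[(i)]
\item For all $k\ge1$ we have $S^{(k)}\le Ck$. More precisely, for all $\theta>0$,
\[
\pi\Big\{v:\ \tk(v)\le \frac{\tc}{\theta k}\Big\}\le\frac C\theta .
\]
\item If $1\le k\le \exp(2\sqrt{\thit})$, and in particular if $1\le k\le n$, then
\[
S^{(k)}\ge\frac{\tc}{\tkb}\ge\frac{\log k}{135}.
\]
\end{enumerate}
\end{theorem}

\begin{table}[h]
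\centering
\begin{tabular}{|l|c|c|c|}
\hline
Bound for all graphs or chains & Earlier work & This article & Attained by\\
\hline
1. $S^{(k)}$ from above & $O(k\log n)$ & $O(k)$ & complete graphs\\
\hline
2. $S^{(k)}$ from below, $k\le n$ & conjectured & $\Omega(\log k)$ & cycles\\
\hline
3. Mass of starts with speed-up $\ge\theta k$ & -- & $O(1/\theta)$ & Example \ref{ex}\\
\hline
\end{tabular}
\caption{\label{tab}General bounds on the speed-up. All implied constants are universal.}
\end{table}

The proof of part (i) passes through four objects, which we now describe in words.
\begin{enumerate}
\item \emph{The walks}: $k$ walks from $v$, which we suppose to cover the graph within $T$ steps.
\item \emph{The source cloud}: a Poisson number of walks from $v$. They are killed at a rate close to $1/T$ near $v$ and at a smaller rate elsewhere. The rate is tuned so that their occupation density has order $kT$ away from $v$.
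\item \emph{The uniform cloud}: walks that are born and killed at that same rate. Their occupation density is constant. Away from $v$, they visit everything that the source cloud visits.
\item \emph{The field}: the Gaussian free field with that rate as its mass. If the uniform cloud covers a set, then the field is $O(\sqrt{kT})$ there. Averaging over $v$ transfers this bound to the massless field, which controls $\tc$.
\end{enumerate}

The main difficulty is the passage from 2 to 3. Sharp lower bounds on cover times come from isomorphism theorems, and these apply to families of paths with constant occupation density. Walks from one vertex are far from this, since they pile up near their source. We remove the pile by \emph{fast-forwarding}, that is, by deleting the time spent outside a domain. We take this idea from Baeumer, Kov\'acs and Toniazzi \cite{BKT}. They use it as a mass conserving boundary condition for one-sided L\'evy processes, and they identify the transition rates of a fast-forwarded lattice walk through a resolvent. Their work stresses that a fast-forwarded process, unlike a reflected one, re-enters the domain where the free process does. It therefore keeps the free potential inside the domain. For us this means that an inequality between potentials which holds only on a domain becomes a global inequality after fast-forwarding. Rost's theorem on stopping distributions \cite{Rost} then turns it into an inclusion of ranges (Theorem \ref{thm:ff}). For chains the operation itself is classical, as the chain watched on a subset \cite{AF}, and we do not need the Skorokhod continuity theory of \cite{BKT}.

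A second difficulty is that killing at the constant rate $1/T$ destroys the slow modes of the free field. We overcome this with the source-dependent rate of Definition \ref{def:q} and the averaging inequality of Theorem \ref{thm:avg}. Viewing killed walks as excursions from an extra vertex follows \cite{HS}. Our two deep inputs are the theorems of Ding, Lee and Peres \cite{DLP} and of Zhai \cite{Zhai}. Part (ii) uses neither of them. It refines an argument of \cite{AAKKLT}, in which each walk travels to the start of one piece of a long walk. The new point is to let almost all walks fail at this task, so that the remaining ones can be very fast.

Section \ref{sec:prelim} collects the facts that we need on reversible chains and Gaussian vectors. Section \ref{sec:maps} studies three operations on families of paths. Section \ref{sec:source} contains the estimates for walks from a common source. Section \ref{sec:main} proves the main results and discusses their sharpness.

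\section{Preliminaries}\label{sec:prelim}

We write $x_+=\max\{x,0\}$ and $\osc f=\max f-\min f$. Logarithms are natural. Measures are row vectors, functions are column vectors, and a function is identified with the operator of multiplication by it.

\subsection{Reversible Markov chains}

The following assumption is in force throughout.
\begin{description}
\item[(H0)] $P$ is an irreducible transition matrix on a set $V$ of $n\ge2$ points, $n<\infty$, and it is reversible with respect to the probability measure $\pi$.
\end{description}
A \emph{walk} is a discrete-time chain with matrix $P$. Simple random walk on a connected graph, lazy or not, is an example. For independent walks $X^1,\dots,X^k$ let
\[
\tau^{(k)}=\min\big\{t\ge0:\ \{X^i_s:i\le k,\ s\le t\}=V\big\}.
\]
Then $\tk(v)=\EE_{v,\dots,v}[\tau^{(k)}]$ and $\tkb=\max_{x_1,\dots,x_k}\EE_{x_1,\dots,x_k}[\tau^{(k)}]$. Let $H_y=\min\{t\ge0:X_t=y\}$ and $\thit=\max_{x,y}\EE_x[H_y]$. Clearly $\thit\le\tc$ and $\tkb\le\tc$.

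Put $c(x,y)=\pi(x)P(x,y)$, $L=I-P$, $\langle f,g\rangle=\sum_x\pi(x)f(x)g(x)$ and
\[
\En(f,g)=\langle f,Lg\rangle=\frac12\sum_{x,y}c(x,y)\big(f(x)-f(y)\big)\big(g(x)-g(y)\big),\qquad \En(f)=\En(f,f).
\]
The commute time $\kappa(x,y)=\EE_x[H_y]+\EE_y[H_x]\le2\thit$ equals the effective resistance for the conductances $c$, see \cite[Chapter 3]{AF}. Hence, by the Dirichlet principle,
\begin{equation}\label{eq:dirichlet}
\big(f(x)-f(y)\big)^2\le2\,\thit\,\En(f)\qquad\text{for all }f\in\R^V\text{ and }x,y\in V.
\end{equation}
Foster's identity $\sum_{x,y}c(x,y)\kappa(x,y)=2(n-1)$ and $\sum_{x,y}c(x,y)=1$ give
\begin{equation}\label{eq:foster}
\thit\ge n-1 .
\end{equation}

\subsection{Gaussian vectors and the free field}

\begin{proposition}\label{prop:gauss}
Let $\xi$ and $\xi'$ be centred Gaussian vectors indexed by the same finite set.
\begin{enumerate}[(i)]
\item If $\EE(\xi_x-\xi_y)^2\le\EE(\xi'_x-\xi'_y)^2$ for all $x,y$, then $\EE\max\xi\le\EE\max\xi'$.
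\item If $\operatorname{Cov}\xi\le\operatorname{Cov}\xi'$ as quadratic forms, then $\EE F(\xi)\le\EE F(\xi')$ for every convex $F\ge0$.
\item If $s>0$ and $\PP[\max\xi<s]\ge3/4$, then $\EE(\max\xi)_+\le2s$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (i) is the Sudakov--Fernique inequality \cite[Theorem 2.2.3]{AT}. The other two parts are standard, and we prove them in \ref{app}.
\end{proof}

Let $\mathcal H$ be the space of functions on $V$ modulo constants, with inner product $\En$. Let $f_1,\dots,f_{n-1}$ be $\En$-orthonormal functions of $\pi$-mean zero, and let $\gamma_1,\dots,\gamma_{n-1}$ be independent standard normal variables. The \emph{free field} is $\eta=\sum_i\gamma_if_i$. For every $u\in\R^V$, the variable $\En(u,\eta)$ is centred normal with variance $\En(u)$. We put
\[
M=\EE\max_{x\in V}\eta_x,\qquad\text{so that}\qquad\EE\osc\eta=2M .
\]
The field pinned at a vertex $o$ is $\eta-\eta_o$, and it has the same expected maximum. We use the following two theorems. In the first, note that our conductances have total mass one.

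\begin{theorem}[Ding, Lee and Peres \cite{DLP}]\label{thm:DLP}
There is a universal constant $C_0$ such that $\tc\le C_0M^2$ under \textup{(H0)}.
\end{theorem}

\begin{theorem}[Zhai \cite{Zhai}, see also Lupu \cite{Lupu}]\label{thm:zhai}
Let $b$ be the conductances of a finite connected network with a distinguished vertex $\partial$. Let $\xi$ be the Gaussian vector with $\xi_\partial=0$ and density proportional to $\exp\big(-\frac12\sum_{\{x,y\}}b(x,y)(\xi_x-\xi_y)^2\big)$. Run the continuous-time chain with jump rates $b(x,y)$ from $\partial$ until it has spent time $t>0$ at $\partial$, and let $\ell_x$ be the time it has spent at $x$. Then the vector $(\sqrt{2\ell_x})_x$ is stochastically dominated by $\big((\xi_x+\sqrt{2t})_+\big)_x$.
\end{theorem}

\section{Killing, fast-forwarding and relaying}\label{sec:maps}

The first two operations of this section act on Poisson families of paths and are used for the upper bound on $S^{(k)}$. The third acts on $k$ walks and is used for the lower bound.

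\begin{definition}
Let $Q$ be a substochastic matrix on a finite set, and suppose that its Green matrix $G=\sum_{i\ge0}Q^i$ is finite. Let $\PP^Q_x$ be the law of the finite path traced by the $Q$-chain from $x$ until it dies. For a finite measure $\mu$, a \emph{$(\mu,Q)$-cloud} is a Poisson point process of paths with intensity $\sum_x\mu(x)\PP^Q_x$. Its \emph{potential} is $\mu G$, so that $\mu G(x)$ is the expected total number of visits to $x$. The cloud \emph{covers} a set $D$ if every point of $D$ lies on one of its paths.
\end{definition}

\subsection{Killing}

\begin{definition}
For $q:V\to(0,\infty)$ let
\[
P_q(x,y)=\frac{P(x,y)}{1+q(x)},\qquad g_q(x,y)=\frac{(L+q)^{-1}(x,y)}{\pi(y)} .
\]
The matrix $g_q$ is symmetric and positive definite. We denote by $\eta^q$ the centred Gaussian vector with covariance $g_q$.
\end{definition}

A $P_q$-chain at $x$ dies with probability $q(x)/(1+q(x))$, and otherwise takes a step of the walk. The density of $\eta^q$ at $f$ is proportional to $\exp(-\frac12\langle f,(L+q)f\rangle)$. Since $I-P_q=(1+q)^{-1}(L+q)$, the potential of a $(\mu,P_q)$-cloud at $x$ is
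\begin{equation}\label{eq:potential}
\pi(x)\big(1+q(x)\big)\sum_v\mu(v)g_q(v,x).
\end{equation}
For $t>0$, we call the $(\mu,P_q)$-cloud with $\mu(x)=t\pi(x)q(x)$ the \emph{uniform cloud at level $t$}.

\begin{proposition}\label{prop:uniform}
The uniform cloud at level $t$ has potential $t\pi(1+q)$. It covers a non-empty set $D\subset V$ with probability at most $\PP[\max_D\eta^q<\sqrt{2t}]$.
\end{proposition}
\begin{proof}
As $(L+q)1=q$, symmetry of $g_q$ gives $\sum_v\pi(v)q(v)g_q(v,x)=\big((L+q)^{-1}q\big)(x)=1$. The first claim now follows from \eqref{eq:potential}.

Add a vertex $\partial$ to $V$. Put $b(x,y)=c(x,y)$ for distinct $x,y\in V$, and $b(x,\partial)=\pi(x)q(x)$. The Gaussian vector of Theorem \ref{thm:zhai} for this network is $\eta^q$. While the chain of that theorem sits at $\partial$, it starts excursions at $x$ at rate $\pi(x)q(x)$. The states visited by an excursion are those of a $P_q$-chain, with immediate repetitions suppressed. So $\{x\in V:\ell_x>0\}$ has the law of the set visited by the uniform cloud. By Theorem \ref{thm:zhai}, it contains $D$ with probability at most $\PP[\min_D\eta^q>-\sqrt{2t}]$. Finally, $-\eta^q$ has the same law as $\eta^q$.
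\end{proof}

\subsection{Fast-forwarding}

\begin{definition}
Let $D$ be a non-empty set of states. The \emph{fast-forwarding map} $\mathrm N_D$ sends a finite path to the subsequence of its entries that lie in $D$. We apply it to a cloud path by path, and discard the empty paths.
\end{definition}

Let $Q_D(x,y)$ be the probability that the $Q$-chain from $x\in D$ visits $D$ again and that its next visit is at $y$. In block notation,
\[
Q_D=Q_{D,D}+Q_{D,D^c}(I-Q_{D^c,D^c})^{-1}Q_{D^c,D}.
\]
The second term reinserts the chain in $D$ at the place where it would have returned. Let $\mu_D(y)=\sum_x\mu(x)\PP^Q_x[\text{the first entry in $D$ is $y$}]$.

\begin{lemma}\label{lem:ff}
The image of a $(\mu,Q)$-cloud under $\mathrm N_D$ is a $(\mu_D,Q_D)$-cloud. Its potential is the restriction of $\mu G$ to $D$, and it covers $D$ if and only if the original cloud does.
\end{lemma}
\begin{proof}
By the strong Markov property at the successive visits to $D$, the map $\mathrm N_D$ sends the intensity $\sum_x\mu(x)\PP^Q_x$ to $\sum_{y\in D}\mu_D(y)\PP_y^{Q_D}$ on non-empty paths. The image of a Poisson process is a Poisson process. The remaining claims hold because $\mathrm N_D$ preserves the number of visits to each point of $D$. For the same reason, the Green matrix of $Q_D$ is the restriction of $G$ to $D\times D$, and so it is finite.
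\end{proof}

The next result is a local form of Rost's theorem \cite{Rost}. Its proof uses the local stopping rule of Lov\'asz and Winkler \cite{LW}.

\begin{theorem}\label{thm:ff}
Suppose that $\mu G(x)\le\mu'G(x)$ for all $x\in D$. Then
\[
\PP[\text{a $(\mu,Q)$-cloud covers }D]\le\PP[\text{a $(\mu',Q)$-cloud covers }D].
\]
\end{theorem}
\begin{proof}
Write $\nu=\mu_D$ and $\nu'=\mu'_D$. By Lemma \ref{lem:ff}, it is enough to find a $(\nu,Q_D)$-cloud whose paths are pieces of the paths of a $(\nu',Q_D)$-cloud. The same lemma shows that the row vector $w=(\nu'-\nu)(I-Q_D)^{-1}$ is non-negative on all of $D$. It satisfies
\begin{equation}\label{eq:balance}
\nu+w=\nu'+wQ_D .
\end{equation}
Put $p(x)=\nu(x)/(\nu(x)+w(x))$, with $0/0=0$. Then $(\nu+w)p=\nu$ and $(\nu+w)(1-p)=w$ pointwise.

Follow each path of the $(\nu',Q_D)$-cloud independently. At each visit to a state $x$, including the initial one, mark the path with probability $p(x)$, unless it has been marked already. Let $\alpha(x)$ be the expected total number of visits to $x$ made by paths that have not been marked before that visit. Then
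\[
\alpha=\nu'+\alpha\,\operatorname{diag}(1-p)\,Q_D .
\]
This equation has exactly one solution, because $0\le\operatorname{diag}(1-p)Q_D\le Q_D$ entrywise and the powers of $Q_D$ are summable. By \eqref{eq:balance} the solution is $\alpha=\nu+w$. Hence the expected number of marks placed at $x$ is $\alpha(x)p(x)=\nu(x)$.

Discard the unmarked paths, and delete from each marked path the part before its mark. By the strong Markov property, the remaining pieces form a Poisson process with intensity $\sum_x\nu(x)\PP_x^{Q_D}$. This is the required cloud.
\end{proof}

\begin{remark}
We comment on the role of fast-forwarding here.
\begin{enumerate}[(i)]
\item In our application $\mu$ is a point mass, and $\mu G\le\mu'G$ may fail badly near that point. Then $(\mu'-\mu)G$ has negative entries, and no stopping rule for the original chain leads from $\mu'$ to $\mu$.
\item Nothing is assumed about the shape of $D$, and the paths may leave and re-enter it any number of times. Killing the chain outside $D$, or suppressing the steps that leave $D$, would change the potential on $D$.
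\end{enumerate}
\end{remark}

\begin{corollary}\label{cor:cloud}
Let $D\subset V$ be non-empty, and suppose that $\sum_v\mu(v)g_q(v,x)\le t$ for all $x\in D$. If a $(\mu,P_q)$-cloud covers $D$ with probability at least $3/4$, then
\[
\EE\big(\max_D\eta^q\big)_+\le2\sqrt{2t}.
\]
\end{corollary}
\begin{proof}
By \eqref{eq:potential}, Proposition \ref{prop:uniform} and Theorem \ref{thm:ff}, the uniform cloud at level $t$ covers $D$ with probability at least $3/4$. Hence $\PP[\max_D\eta^q<\sqrt{2t}]\ge3/4$, and Proposition \ref{prop:gauss}-(iii) applies.
\end{proof}

\subsection{Relaying}

Here we again delete initial pieces of paths, this time in order to join what is left into a single walk.

\begin{proposition}\label{prop:relay}
Let $s\ge0$ be an integer and $p>0$. Suppose that $\PP_x[H_y\le s]\ge p$ for all $x,y\in V$. Then, for every $k\ge1$,
\[
\tkb\le2s+2+\frac{64\,\tc}{pk}.
\]
\end{proposition}
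\begin{proof}
If $pk<4$, the claim follows from $\tkb\le\tc$. Otherwise put
\[
m=\lfloor pk/4\rfloor\ge pk/8,\qquad l=\lceil4\tc/m\rceil\le\frac{32\,\tc}{pk}+1 .
\]
Let $X^1,\dots,X^k$ have arbitrary starting points, and extend the list by infinitely many further independent walks. Place a baton at any vertex $y_0$ and examine the walks in order. Suppose that the baton is at $y$ when $X^i$ is examined. If $X^i$ does not hit $y$ by time $s$, discard it. If it does, keep the $l$ steps that follow its first visit to $y$, and move the baton to the end of this piece.

Given $X^1,\dots,X^{i-1}$, a piece of $X^i$ is kept with probability at least $p$. Given in addition that it is kept, the piece has the law of $l$ steps of a walk from the baton, by the strong Markov property. So the first $m$ pieces concatenate to a walk from $y_0$ of length $ml\ge4\tc$. By Markov's inequality, this walk covers $V$ with probability at least $3/4$. The number of walks examined to obtain $m$ pieces has mean at most $m/p\le k/4$. It is therefore at most $k$ with probability at least $3/4$.

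When both events occur, $\tau^{(k)}\le s+l$. Thus $\PP[\tau^{(k)}>s+l]\le1/2$ for every $k$-tuple of starting points. The Markov property at the multiples of $s+l$ gives $\tkb\le2(s+l)$.
\end{proof}

\section{Walks from a common source}\label{sec:source}

In Section \ref{sub:rate} we choose the killing rate for each source, and in Section \ref{sub:avg} we average the resulting fields. Section \ref{sub:hit} supplies the hitting estimate needed for relaying.

\subsection{A killing rate adapted to the source}\label{sub:rate}

Fix an integer $T\ge1$ and a real number $a\ge1$. Put $\lambda=1/T$ and
\[
K=\lambda(L+\lambda)^{-1}=\frac{\lambda}{1+\lambda}\sum_{i\ge0}(1+\lambda)^{-i}P^i .
\]
This is a stochastic matrix with positive entries, and it is reversible with respect to $\pi$.

\begin{definition}\label{def:q}
For $v\in V$ let
\[
h_v(x)=\frac{K(v,x)}{\pi(x)},\qquad q_v=\frac{\lambda h_v}{a+h_v},\qquad D_v=\{x:h_v(x)\le a\},\qquad W_v=\EE\big(\max_{D_v}\eta^{q_v}\big)_+ .
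\]
\end{definition}

The set $D_v$ is non-empty because $h_v$ has $\pi$-mean one. Note also that $0<q_v\le\lambda$.

\begin{lemma}\label{lem:q}
The following statements hold.
\begin{enumerate}[(i)]
\item $g_{q_v}(v,x)=T\big(a+h_v(x)\big)$ for all $v,x\in V$.
\item $\pi\{v:x\notin D_v\}\le1/a$ for every $x\in V$.
\item $\sum_v\pi(v)\big\langle q_v,(f-f(v))^2\big\rangle\le\frac2a\,\En(f)$ for every $f\in\R^V$.
\end{enumerate}
\end{lemma}
\begin{proof}
By reversibility, $h_v(x)=h_x(v)=K(x,v)/\pi(v)$. Hence $(L+\lambda)h_v=\lambda\mathbf 1_v/\pi(v)$, and
\[
(L+q_v)(a+h_v)=Lh_v+\lambda h_v=\lambda\mathbf 1_v/\pi(v).
\]
Applying $(L+q_v)^{-1}$ gives (i). Part (ii) is Markov's inequality, since $\sum_v\pi(v)h_v(x)=1$. For (iii) we use $q_v\le\lambda h_v/a$, which bounds the sum by
\[
\frac\lambda a\sum_{v,x}\pi(v)K(v,x)\big(f(x)-f(v)\big)^2=\frac{2}a\big\langle f,\lambda(I-K)f\big\rangle .
\]
By the spectral theorem, $\lambda(I-K)=\lambda L(L+\lambda)^{-1}\le L$.
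\end{proof}

\begin{proposition}\label{prop:source}
If $\PP_{v,\dots,v}[\tau^{(k)}\le T]\ge4/5$, then $W_v\le19\sqrt{akT}$.
\end{proposition}
\begin{proof}
Consider the $(\mu,P_{q_v})$-cloud with $\mu=22k\,\mathbf 1_v$. Realise each of its paths by an infinite walk $X$ from $v$ and independent uniform variables $U_0,U_1,\dots$ on $[0,1]$. The path ends at the first time $i$ at which $U_i\le q_v(X_i)/(1+q_v(X_i))$.

Call a path \emph{long} if $U_i>\lambda/(1+\lambda)$ for all $i<T$. This event is independent of $X$ and has probability $(1+\lambda)^{-T}\ge e^{-1}$. Since $q_v\le\lambda$, a long path contains $X_0,\dots,X_T$. The number $N$ of long paths is Poisson with mean at least $22k/e\ge8k$. Therefore
\[
\PP[N<k]\le e^k\,\EE[e^{-N}]\le\exp\big(k-8k(1-e^{-1})\big)\le e^{-4}.
\]
Given $N$, the walks underlying the long paths are independent walks from $v$. So the cloud covers $V$, and hence $D_v$, with probability at least $\frac45(1-e^{-4})>\frac34$.

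By Lemma \ref{lem:q}-(i), $22k\,g_{q_v}(v,x)\le44akT$ for $x\in D_v$. Corollary \ref{cor:cloud} with $t=44akT$ gives $W_v\le2\sqrt{88akT}\le19\sqrt{akT}$.
\end{proof}

\subsection{Averaging over the source}\label{sub:avg}

We realise a part of each field $\eta^{q_v}$ as a linear image of the one field $\eta$. Define
\[
A_v=(L+q_v)^{-1}L,\qquad \overline A=\sum_v\pi(v)A_v .
\]
These operators on $\R^V$ annihilate constants, so they also act on $\mathcal H$. The proof of the last claim below is modelled on the stable decomposition argument for additive Schwarz methods, see \cite{Xu}.

\begin{lemma}\label{lem:A}
For every $v\in V$ the following statements hold.
\begin{enumerate}[(i)]
\item $A_vf(x)\le\osc f$ for all $f\in\R^V$ and $x\in V$.
\item $\operatorname{Cov}(A_v\eta)\le\operatorname{Cov}(\eta^{q_v})$.
\item On $\mathcal H$, the operator $A_v$ is self-adjoint and $0\le A_v\le I$. Moreover $\frac a{a+2}I\le\overline A\le I$.
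\end{enumerate}
\end{lemma}
\begin{proof}
We have $A_v=I-\Pi_v$ with $\Pi_v=(L+q_v)^{-1}q_v$. The matrix $\Pi_v$ has non-negative entries, and $\Pi_v1=1$ because $(L+q_v)1=q_v$. This gives (i).

For (ii), let $f\in\R^V$ and $u=(L+q_v)^{-1}f$. Then $\langle f,A_v\eta\rangle=\langle u,L\eta\rangle=\En(u,\eta)$. The variance of this variable is
\[
\En(u)\le\langle u,(L+q_v)u\rangle=\langle f,(L+q_v)^{-1}f\rangle=\operatorname{Var}\langle f,\eta^{q_v}\rangle .
\]

For (iii), the expression $\En(f,A_vg)=\langle Lf,(L+q_v)^{-1}Lg\rangle$ is symmetric in $f$ and $g$. Completing the square gives
\begin{equation}\label{eq:variational}
\En(f,A_vf)=\max_{u\in\R^V}\Big\{2\En(f,u)-\En(u)-\langle q_v,u^2\rangle\Big\}.
\end{equation}
The maximum is at least $0$, by taking $u=0$. It is at most $\En(f)$, because $2\En(f,u)-\En(u)\le\En(f)$. Now put $\sigma=a/(a+2)$ and take $u=\sigma(f-f(v))$ in \eqref{eq:variational}. Averaging over $v$ and using Lemma \ref{lem:q}-(iii), we obtain
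\[
\En(f,\overline Af)\ge\Big(2\sigma-\sigma^2\Big(1+\frac2a\Big)\Big)\En(f)=\sigma\,\En(f).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:avg}
For every $\Sigma\subset V$,
\[
\Big(\pi(\Sigma)-\frac4a\Big)M\le\sum_{v\in\Sigma}\pi(v)W_v .
\]
\end{theorem}
\begin{proof}
For $x,y\in V$, let $e_{xy}\in\mathcal H$ represent the functional $f\mapsto f(x)-f(y)$. If $B$ is one of the operators $I$, $A_v$ and $\overline A$, then $B$ is self-adjoint on $\mathcal H$. Hence
\[
B\eta(x)-B\eta(y)=\En(e_{xy},B\eta)=\En(Be_{xy},\eta)
\]
has variance $\En(Be_{xy})$. By Lemma \ref{lem:A}-(iii),
\[
\En(A_ve_{xy})\le\En(e_{xy})\qquad\text{and}\qquad\En(\overline Ae_{xy})\ge\Big(\frac a{a+2}\Big)^2\En(e_{xy}).
\]
Proposition \ref{prop:gauss}-(i) therefore gives
\begin{equation}\label{eq:SF}
\EE\max_VA_v\eta\le M\qquad\text{and}\qquad\EE\max_V\overline A\eta\ge\frac a{a+2}M\ge\Big(1-\frac2a\Big)M .
\end{equation}

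Next we bound $\overline A\eta$ from above. By Lemma \ref{lem:A}-(i), for all $v$ and $x$,
\[
A_v\eta(x)\le\big(\max_{D_v}A_v\eta\big)_++\mathbf 1_{\{x\notin D_v\}}\osc\eta .
\]
We use this for $v\in\Sigma$, and we use $A_v\eta(x)\le\max_VA_v\eta$ for $v\notin\Sigma$. Averaging over $v$ and applying Lemma \ref{lem:q}-(ii), we find that for every $x$,
\[
\overline A\eta(x)\le\sum_{v\in\Sigma}\pi(v)\big(\max_{D_v}A_v\eta\big)_++\sum_{v\notin\Sigma}\pi(v)\max_VA_v\eta+\frac1a\osc\eta .
\]
The right-hand side does not depend on $x$. By Lemma \ref{lem:A}-(ii) and Proposition \ref{prop:gauss}-(ii), we have $\EE(\max_{D_v}A_v\eta)_+\le W_v$. Taking the maximum over $x$ and then expectations, and using \eqref{eq:SF}, we conclude that
\[
\Big(1-\frac2a\Big)M\le\sum_{v\in\Sigma}\pi(v)W_v+\big(1-\pi(\Sigma)\big)M+\frac2aM .\qedhere
\]
\end{proof}

\begin{remark}
Theorem \ref{thm:avg} holds uniformly in $T$. This would be false with the constant rate $\lambda$ in place of $q_v$. On a cycle with $T$ much smaller than $n^2$, the field $\eta^\lambda$ has a much smaller maximum than $\eta$, because every vertex is tied to $\partial$. The rate $q_v$ ties to $\partial$ essentially only the vertices near $v$. By Lemma \ref{lem:q}-(iii), this costs little energy on average over $v$.
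\end{remark}

\subsection{Early hitting}\label{sub:hit}

The first bound below comes from a discrete form of Moser's logarithmic energy estimate \cite{Moser}.

\begin{proposition}\label{prop:hit}
For all $x,y\in V$ and $\beta>0$,
\begin{equation}\label{eq:laplace}
\EE_x\big[(1+\beta)^{-H_y}\big]\ge\exp\big(-\sqrt{2\beta\,\thit}\big).
\end{equation}
Consequently, if $j\ge2$ is a real number with $\log j\le\sqrt{\thit}$, then
\[
\PP_x[H_y\le s]\ge\frac1{2j}\qquad\text{for }s=\Big\lceil\frac{8\,\thit}{\log j}\Big\rceil .
\]
\end{proposition}
\begin{proof}
Let $f(z)=\EE_z[(1+\beta)^{-H_y}]\in(0,1]$ and $\varphi=\log f$. Off $y$ we have $Pf=(1+\beta)f$, and $Pf(y)\le1=f(y)$. By symmetry of $c$,
\[
\beta\ge\sum_z\pi(z)\Big(\frac{Pf(z)}{f(z)}-1\Big)=\sum_{z,z'}c(z,z')\Big(\cosh\big(\varphi(z')-\varphi(z)\big)-1\Big)\ge\En(\varphi).
\]
As $\varphi(y)=0$, \eqref{eq:dirichlet} gives $\varphi(x)^2\le2\beta\,\thit$. This proves \eqref{eq:laplace}.

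Now take $\beta=(\log j)^2/(2\thit)$, which is at most $1$. The right-hand side of \eqref{eq:laplace} equals $1/j$, and $(1+\beta)^{-s}\le e^{-\beta s/2}\le j^{-2}$. Hence
\[
\PP_x[H_y\le s]\ge\EE_x\big[(1+\beta)^{-H_y}\big]-(1+\beta)^{-s}\ge\frac1j-\frac1{j^2}\ge\frac1{2j}.\qedhere
\]
\end{proof}

\section{Bounds on the speed-up}\label{sec:main}

We now combine the operations of Section \ref{sec:maps} with the estimates of Section \ref{sec:source}. Theorems \ref{thm:upper} and \ref{thm:lower} together prove Theorem \ref{thm:intro}.

\subsection{The speed-up is at most linear}

\begin{theorem}\label{thm:upper}
Assume \textup{(H0)} and let $C=6\cdot10^4\,C_0$, with $C_0$ as in Theorem \ref{thm:DLP}. Then, for all $k\ge1$ and $\theta>0$,
\[
\pi\Big\{v:\ \tk(v)\le\frac{\tc}{\theta k}\Big\}\le\frac C\theta .
\]
In particular, $S^{(k)}\le Ck$.
\end{theorem}
\begin{proof}
Let $\Sigma$ be the set in question. We may suppose that $\varepsilon=\pi(\Sigma)>0$. As $n\ge2$, walks from a common vertex have $\tau^{(k)}\ge1$, and so $\tc/(\theta k)\ge1$. We apply Section \ref{sec:source} with
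\[
T=\Big\lfloor\frac{5\,\tc}{\theta k}\Big\rfloor\qquad\text{and}\qquad a=\frac8\varepsilon .
\]
For $v\in\Sigma$, Markov's inequality gives $\PP_{v,\dots,v}[\tau^{(k)}>T]\le\tk(v)/(T+1)\le1/5$. Hence $W_v\le19\sqrt{akT}$, by Proposition \ref{prop:source}. Theorem \ref{thm:avg} now reads $\frac\varepsilon2M\le19\,\varepsilon\sqrt{akT}$. With Theorem \ref{thm:DLP} this gives
\[
\tc\le C_0M^2\le38^2\,C_0\,akT\le38^2\cdot40\cdot C_0\,\frac{\tc}{\varepsilon\theta}.
\]
Since $38^2\cdot40=57760$, we obtain $\varepsilon\le C/\theta$.

For the last claim take $\theta=S^{(k)}/k$. Then $\Sigma=V$, and so $\theta\le C$.
\end{proof}

\subsection{The speed-up is at least logarithmic}

\begin{theorem}\label{thm:lower}
Assume \textup{(H0)}. For every $k\ge1$ and every real $j\ge2$ with $\log j\le\sqrt{\thit}$,
\begin{equation}\label{eq:tradeoff}
\tkb\le\frac{128\,j\,\tc}{k}+\frac{20\,\thit}{\log j}.
\end{equation}
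Moreover, $\tkb\le135\,\tc/\log k$ whenever $2\le k\le\exp(2\sqrt{\thit})$. This range contains all $k$ with $2\le k\le n$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:hit}, we may apply Proposition \ref{prop:relay} with $p=1/(2j)$ and $s=\lceil8\thit/\log j\rceil$. Since $\thit/\log j\ge\sqrt{\thit}\ge1$, we have $2s+2\le20\thit/\log j$. This proves \eqref{eq:tradeoff}.

If $k\le3$, the second claim follows from $\tkb\le\tc$. If $4\le k\le\exp(2\sqrt{\thit})$, we take $j=\sqrt k$ in \eqref{eq:tradeoff} and obtain
\begin{equation}\label{eq:sqrt}
\tkb\le\frac{128\,\tc}{\sqrt k}+\frac{40\,\thit}{\log k}.
\end{equation}
The claim follows from $\thit\le\tc$, $\log k\le(2/e)\sqrt k$ and $256/e+40<135$. Finally, $\log n\le2(\sqrt n-1)\le2\sqrt{n-1}\le2\sqrt{\thit}$ by \eqref{eq:foster}.
\end{proof}

\subsection{Consequences and sharpness}

The first part of the next corollary shows that, for large $k$, the speed-up can be as small as logarithmic only when $\tc$ and $\thit$ have the same order.

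\begin{corollary}
Assume (H0).
\begin{enumerate}[(i)]
\item If $4\le k\le n$, then $S^{(k)}\ge\frac1{168}\min\big\{\sqrt k,\ (\tc/\thit)\log k\big\}$.
\item If $k\le\tc/\thit$, then $k/285\le S^{(k)}\le Ck$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (i) follows from \eqref{eq:sqrt}. For (ii), take $j=2$ in \eqref{eq:tradeoff} to get $\tkb\le256\,\tc/k+29\,\thit$, and use Theorem \ref{thm:upper}.
\end{proof}

Combining Theorem \ref{thm:upper} with the upper bound on $\tkb$ in \cite{HS} extends the conclusion that $S^{(k)}$ has order $k$ to all $k\le\tc/t_{\mathrm{mix}}$.

\begin{example}\label{ex}
The bound $C/\theta$ in Theorem \ref{thm:upper} has the right order. Fix $\varepsilon\in(0,1/2]$. Take $k$ so large that $k\,(0.7)^{k-1}\le\varepsilon$, and take $r\ge k/\varepsilon$. On $V=\{-1,0,1\}$ let
\[
\pi(0)=\varepsilon,\qquad\pi(\pm1)=\frac{1-\varepsilon}2,\qquad c(0,\pm1)=\frac1r,\qquad c(-1,1)=0,
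\]
and put the remaining conductance on loops. Then $\tc\ge\thit=r$, and we check in \ref{app} that
\begin{equation}\label{eq:example}
\tk(0)\le8\varepsilon r/k .
\end{equation}
So for $\theta=1/(8\varepsilon)$, the set in Theorem \ref{thm:upper} has mass at least $1/(8\theta)$.
\end{example}

\begin{remark}
We close with the limits of these results.
\begin{enumerate}[(i)]
\item Theorem \ref{thm:lower} needs some restriction on $k$, because $\tk$ is never smaller than the diameter of the graph. On the cycle, $\tc$ and $\thit$ have order $n^2$, so the range $\log k=O(\sqrt{\thit})$ is optimal there.
\item Theorem \ref{thm:lower} is false without reversibility. The deterministic rotation of an $n$-cycle has $\tk=n-1$ for every $k$.
\item Theorem \ref{thm:ff} does not use reversibility, but Proposition \ref{prop:uniform} and Theorem \ref{thm:avg} do. We do not know whether $S^{(k)}=O(k)$ holds for all irreducible chains.
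\end{enumerate}
\end{remark}

\appendix
\section{Additional proofs}\label{app}

\begin{proof}[Proof of Proposition \ref{prop:gauss}-(ii) and (iii)]
In (ii), $\xi'$ has the law of $\xi+\xi''$, where $\xi''$ is an independent centred Gaussian vector. Jensen's inequality, applied conditionally on $\xi$, gives the claim.

For (iii), let $\Phi$ be the standard normal distribution function and $\sigma^2=\max_x\operatorname{Var}\xi_x$. We may suppose that $\sigma>0$. For a coordinate of maximal variance, $\Phi(s/\sigma)=\PP[\xi_x<s]\ge3/4$. Hence $\sigma\le3s/2$. The median of $\max\xi$ is at most $s$. So the Gaussian isoperimetric inequality \cite[Section 3.1]{LT} gives $\PP[\max\xi>s+u]\le1-\Phi(u/\sigma)$ for $u\ge0$. Integrating in $u$, we get $\EE(\max\xi)_+\le s+\sigma/\sqrt{2\pi}\le2s$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:example}]
The commute time between $-1$ and $1$ is $2r$, so $\thit=\EE_{-1}[H_1]=r$ by symmetry. The walk leaves $0$ with probability $p=2/(\varepsilon r)\le1$ at each step, and then goes to either side with equal probability. Hence
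\[
\PP_0[H_1>t]\le\tfrac12\big(1+e^{-pt}\big).
\]
The right-hand side is at most $1-pt/4\le e^{-pt/4}$ for $t\le1/p$, and at most $0.7$ for $t>1/p$. The time $\tau^{(k)}$ is at most the sum of the first times at which some walk visits $1$ and some walk visits $-1$. Therefore
\[
\tk(0)\le2\sum_{t\ge0}\PP_0[H_1>t]^k\le2\Big(1+\frac4{pk}+(0.7)^{k-1}\EE_0[H_1]\Big)\le2+\frac{4\varepsilon r}k+2r\,(0.7)^{k-1}.
\]
By the choice of $k$ and $r$, the first and last terms are each at most $2\varepsilon r/k$.
\end{proof}

\end{document}
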